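\documentclass{article}
\usepackage{amsthm,amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{{\mathbb R}}
\newcommand{\p}{\partial}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\jz}{\langle\zeta\rangle}

\begin{document}
\title{Degenerate Neck Pinching Under Mean Curvature Flow\\ and Critical Points of Real Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We study degenerate cylindrical singularities of the mean curvature flow, in every dimension and without symmetry. To each of them we attach a power series $W$ on the axis of the cylinder. When $W$ has an isolated critical point, we prove that the singularity is isolated in space-time, that the flow is topologically $|y|^2=W(x)-t$, and that $W$ determines the blow-up rate of the curvature. Conversely, every polynomial of order at least three with an isolated critical point occurs, to any order, at the first singular time of a closed mean convex flow. Hence such flows realize the topological type of every isolated real analytic critical point of index at least two, and every rational blow-up exponent in $[\frac78,1)$.

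\section{Introduction}
This paper concerns the shapes which hypersurfaces $M_t\subset\R^{n+1}$ can take when they pinch under the mean curvature flow $\p_tX=\vec H$. By a flow we mean a unit-regular integral Brakke flow of finite entropy. This covers smooth closed flows up to their first singular time, and mean convex level set flows for all time.

Write $n=k+q$ with $k,q\ge1$, and $X=(x,y)\in\R^k\times\R^{q+1}$. We place the singular point at $X=0$, $t=0$. It is \emph{cylindrical} if $|t|^{-1/2}M_t$ converges, locally smoothly and with multiplicity one, to $\{|y|^2=2q\}$ as $t\uparrow0$. Near such a point $M_t=\{u=t\}$ for a function $u$, the arrival time \cite{CHH,CHHW,BL}. It satisfies
\begin{equation}\label{eq:F}
F[u]:=\Delta u-\frac{\nabla^2u(\nabla u,\nabla u)}{|\nabla u|^2}+1=0 .
\end{equation}
The singular points are the critical points of $u$, and $H=1/|\nabla u|$ elsewhere.

Pinching was first understood for surfaces of revolution, where $k=1$; see Huisken \cite{Hu} and Altschuler, Angenent and Giga \cite{AAG}. Gang and Sigal \cite{GS} described it in detail for an open set of such surfaces. Their solutions pinch at one point and approach the cylinder at the rate $1/|\log|t||$. The symmetry was removed in \cite{GKS,GK}; see also \cite{CDS}.

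Sun and Xue \cite{SX} defined the corresponding \emph{nondegenerate} singularities for all $k$. These are isolated, and they change the topology as Morse critical points do \cite{SX,SWX1}. Sz\'ekelyhidi \cite{Sz} and Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS} proved that generic flows in $\R^3$, and generic mean convex flows, have no other cylindrical singularities.

We consider the opposite case. A cylindrical singular point is \emph{degenerate} if the convergence to the cylinder is as fast as some positive power of $|t|$. Such points appear at thresholds between generic behaviours. Angenent and Vel\'azquez \cite{AV} constructed degenerate surfaces of revolution, indexed by an integer $m\ge3$, whose curvature blows up like $|t|^{-1+1/m}$. Chen \cite{Ch} produced degenerate neckpinches at later singular times.

For general $k$, Sun, Wang and Xue \cite{SWX} identified the leading eigenfunction in the approach to the cylinder. When $k\ge2$ this eigenfunction need not determine the picture, because its top order part can have lines of critical points. To our knowledge it was not known which degenerate singularities exist for $k\ge2$, which of them are isolated, what they do to the topology, or how fast they form. If the Euclidean metric may be perturbed, then any closed subset of the axis can be the singular set, by Tsiamis \cite{Ts}.

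Our description rests on two kinds of exact solutions of \eqref{eq:F}:
\begin{enumerate}
\item the shrinking cylinder $B_0(|y|)$, where $B_0(r):=-r^2/2q$;
\item for each $e\in\R^k$ of length $p>0$, the product of $\R^{k-1}$ with a translating bowl,
\begin{equation}\label{eq:bowl}
e\cdot x+B_p(|y|),\qquad B_p(r):=p^2U(r/p)+p^2\log p .
\end{equation}
\end{enumerate}
Here $U$ is the smooth even solution of $U''/(1+U'^2)+qU'/r+1=0$ with $U=-r^2/2q+\log r+o(1)$ at infinity. It satisfies $-U'\asymp r$; see \cite{CSS}. We show that a degenerate singularity is made of these solutions, with $e$ replaced by the gradient of a function of $x$.

In Section \ref{sec:rep} we attach to every degenerate singular point two formal power series in $x$. The \emph{profile} $W$ is real valued and vanishes to order at least three. The \emph{axis} $c$ has values in $\R^{q+1}$ and vanishes to order at least two. We say that $W$ is of \emph{finite type} if, for some $N$, its Taylor polynomials of large degree satisfy
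\begin{equation}\label{eq:type}
|\nabla W(x)|\gtrsim|x|^N\quad\text{near }0 .
\end{equation}
For a convergent series this says that $0$ is an isolated critical point. A series with finite Milnor number is of finite type, so the series which are not form a set of infinite codimension \cite{To}. Our two main results are as follows.

\begin{theorem}\label{thm:main}
Let $0$ be a degenerate singular point whose profile is of finite type. Replace $W$ and $c$ by their Taylor polynomials of a sufficiently large degree, and put
\[
y-c(x)=r\omega\ \ (r\ge0,\ |\omega|=1),\qquad p:=|\nabla W(x)|,\qquad\sigma:=p+r .
\]
\begin{enumerate}
\item[(i)] As $X\to0$,
\begin{equation}\label{eq:asym}
u=W(x)+B_p(r)+o(\sigma^2),\qquad\nabla u=\big(\nabla W(x),\,B_p'(r)\omega\big)+o(\sigma).
\end{equation}
\item[(ii)] The singular point is isolated in space-time. There is a germ of a homeomorphism $\Phi$, which is a diffeomorphism away from $0$, such that $u\circ\Phi=W(x)-|y|^2$.
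\item[(iii)] If the flow is rescaled by its mean curvature at regular points tending to $0$, then every limit is the shrinking cylinder or the product of $\R^{k-1}$ with a bowl.
\item[(iv)] Let $\delta$ be small. If $W\ge0$ near $0$, then $H\lesssim|t|^{-1/2}$ on $M_t\cap\{|X|\le\delta\}$ for $t<0$. Otherwise, as $t\uparrow0$,
\[
\max_{M_t\cap\{|X|\le\delta\}}H=\frac{1+o(1)}{\min\{|\nabla W(x)|:W(x)=t,\ |x|\le\delta\}}=(C+o(1))\,|t|^{-\vartheta}
\]
with $C>0$ and a rational $\vartheta\in[\frac23,1)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:exist}
Let $k,q,\ell\ge1$. Let $P$ be a polynomial on $\R^k$ which vanishes to order at least three at $0$ and has an isolated critical point there. Then there is a smooth closed embedded mean convex hypersurface in $\R^{k+q+1}$ whose flow has exactly one singular point at its first singular time. This point is degenerate, and its profile is $P+O(|x|^\ell)$.
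\end{theorem}

The Hessian of the arrival time has at least two negative eigenvalues at every critical point \cite{CM2}. Topologically, nothing more is required.

\begin{corollary}\label{cor:top}
Let $f$ be a real analytic germ on $\R^{n+1}$ with $f(0)=0$ and an isolated critical point at $0$, where its Hessian has at least two negative eigenvalues. Then some closed mean convex flow has a single singular point at its first singular time, near which $u\circ\Phi=f$ for a germ of a homeomorphism $\Phi$.
\end{corollary}

\begin{corollary}\label{cor:rate}
For every rational $\vartheta\in[\frac78,1)$ there is, in some dimension, a smooth closed mean convex flow with $\max H=(C+o(1))|t|^{-\vartheta}$ as $t\uparrow0$, where $C>0$. In $\R^4$ all the exponents $\vartheta=1-\frac b{2a}$ occur, for integers $b\ge2$ and $a\ge b(b+1)$.
\end{corollary}

Remarks
\begin{enumerate}
\item[1)] The profile $\mathrm{Re}\,(x_1+ix_2)^m$, $m\ge3$, gives a hypersurface in $\R^4$ which locally breaks into $m$ pieces at one point. The profile $-(x_2^3-x_1^4)^2-x_1^6x_2^2$ gives the exponent $\frac{23}{26}$, which is not of the form $1-\frac1m$. The analogous question about rates outside the known discrete list was asked for the Ricci flow in \cite{AIK}.
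\item[2)] For $k=1$ finite type means $W\ne0$. Theorem \ref{thm:main} then says that the rates of \cite{AV} are the only Type II rates, with no assumption of symmetry.
\item[3)] We do not describe singularities whose profile is not of finite type. They exist: a thin torus of revolution collapsing to a circle has $W=0$. Nor do we treat the intermediate singularities, possible for $k\ge2$, which are nondegenerate in only some directions of the axis.
\end{enumerate}

The earlier results nearest to ours are \cite{AV} and \cite{SWX}. For the semilinear heat equation, Merle and Zaag \cite{MZ} constructed a two-dimensional example in which a term of higher order removes the critical lines of the leading term.

The difficulty is that \eqref{eq:type} may depend on terms of arbitrarily high order. These are hidden below many larger modes, and their effect is felt only far outside the region $|x|\lesssim|t|^{1/2}$. We expand $u$ in a series in which $\nabla W/r$ is treated as an independent small variable. This series stays accurate until $r$ is comparable to $|\nabla W|$. We then carry the closeness of $u$ to the series into that whole region by a maximum principle which needs no boundary condition at small $r$.

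Several tools are borrowed. Expansions in powers and logarithms with a free function as leading datum go back, for blow-up problems, to Kichenassamy and Littman \cite{KL}. The shooting argument is of the kind used in \cite{AV,BK}. The use of pseudolocality to extend graphical regions follows \cite{CM1,BL2}, and $\Phi$ is built by the method of Kuo \cite{Kuo}.

Section \ref{sec:arr} collects facts about the arrival time. Sections \ref{sec:almost} and \ref{sec:rep} construct the almost solutions and define the profile. Two a priori estimates are stated in Section \ref{sec:apriori}. The results above are derived from them in Sections \ref{sec:main} and \ref{sec:exist}, and the estimates are proved in Sections \ref{sec:prop} and \ref{sec:shoot}.

We write $A\lesssim B$ if $A\le CB$ with $C$ independent of the point and of the time, and $A\asymp B$ if also $B\lesssim A$.

\section{The Arrival Time}\label{sec:arr}
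We use the following known results.
\begin{itemize}
\item[(R1)] \cite[Section 1.3]{BL}. Near a cylindrical singular point, $M_t=\{u=t\}$ with $u$ continuous. All nearby singular points are spherical, or cylindrical with an axis of dimension at most $k$. At nearby regular points $u$ is smooth, $H=1/|\nabla u|>0$, and the flow rescaled by $H$ is as close as we wish, in any fixed $C^j$ norm, to a convex noncollapsed ancient flow. The same holds in a fixed forward neighbourhood, at the scale of the cylinder, of any time slice which is sufficiently close to a cylinder.
\item[(R2)] \cite[Theorem 1.4]{SWX}. At a degenerate singular point there is $\kappa>0$ such that, for small $|t|$, $t<0$, the part of $|t|^{-1/2}M_t$ in $\{|x|,|y|\le|t|^{-\kappa}\}$ is a graph over the cylinder. The graph function has $C^2$ norm at most $1$ and Gaussian $L^2$ norm $O(|t|^\kappa)$.
\item[(R3)] Pseudolocality \cite{INS} and interior estimates \cite{EH}. If in a ball of radius $R$ a time slice is a smooth graph, with bounds on all derivatives at scale $R$, then the flow stays smooth, with such bounds, in the ball of radius $R/2$ for a time $\gtrsim R^2$.
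\item[(R4)] \cite{Wh}. Suppose that the domains of mean convex level set flows, and their complements, converge in the Hausdorff sense in an open set of space-time to those of a smooth flow. Then the convergence is smooth.
\end{itemize}

We call a $C^{1,1}$ function $u$ a \emph{solution} if it solves \eqref{eq:F} in the viscosity sense. That is, if $\varphi$ is smooth and $\pm(u-\varphi)$ has a local maximum, then at that point
\begin{equation}\label{eq:visc}
\pm\big(\Delta\varphi-\nabla^2\varphi(\nu,\nu)+1\big)\ge0
\end{equation}
for some unit vector $\nu$, which is $\nabla\varphi/|\nabla\varphi|$ if $\nabla\varphi\ne0$. This property passes to locally uniform limits. Where $\nabla u\ne0$, the level sets are graphs of bounded curvature moving by mean curvature. So $u$ is smooth there, and solutions with bounded Hessians which converge to it converge smoothly there.

\begin{lemma}\label{lem:C11}
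In the situations of {\rm(R1)}, $u$ is a solution with $|\nabla^2u|\le C(n)$, and its critical points are exactly the singular points.
\end{lemma}
\begin{proof}
At regular points the entries of $\nabla^2u$ are, up to sign, those of $A/H$, $\nabla H/H^2$ and $\p_tH/H^3$, where $A$ is the second fundamental form. These are bounded by $C(n)$ on noncollapsed ancient flows \cite{HK,HK2}, hence on our flow. By \cite{Wh0} the singular set has dimension at most $k\le n-1$, so almost every segment avoids it. Thus $u\in C^{1,1}$. Since \eqref{eq:F} holds almost everywhere, Jensen's lemma gives \eqref{eq:visc}. Regular points are not critical by (R1), and non-critical points are regular by the remark above.
\end{proof}

We need a maximum principle in an infinite solid cylinder.

\begin{lemma}\label{lem:liou}
Let $u$ be a solution on $\R^{n+1}$ with bounded Hessian. Let $B$ be either $B_0(|y|)$ or $e\cdot x+U(|y|)$ with $|e|=1$. Then, for each $R>0$ and either sign,
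\[
\sup_{|y|\le R}\pm(u-B)=\sup_{|y|=R}\pm(u-B).
\]
\end{lemma}
\begin{proof}
Suppose the left side is larger. Then the right side is finite, and so is the left side, because $\pm(u-B)+C|y|^2$ is convex in $y$.

Change the radial part of $B$, by a uniformly small amount on $[0,R]$, to obtain a function $\varphi$ for which \eqref{eq:visc} fails at every point and for every permitted $\nu$. For the bowl take $U(\lambda r)/\lambda$ with $\pm(\lambda-1)>0$, which gives $F=1-\lambda$. For the cylinder and the upper sign take $\lambda B_0$ with $\lambda>1$. For the cylinder and the lower sign take $\varphi'(r)=-r^3/(q(r^2+\epsilon))$. Then $F=\epsilon/(r^2+\epsilon)$ for $r>0$, and $\nabla^2\varphi=0$ at $r=0$.

For small $\epsilon'$ the function $\pm(u-\varphi)-\epsilon'|x|^2$ attains its maximum over $\{|y|\le R\}$ at an interior point, where $\epsilon'|x|^2\lesssim1$. Apply \eqref{eq:visc} there and let $\epsilon'\to0$. The derivatives of $\varphi$ do not depend on $x$, so we obtain \eqref{eq:visc} for $\varphi$ at some point. This is a contradiction.
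\end{proof}

\section{Collapse Variables and Almost Solutions of All Orders}\label{sec:almost}
Put $\tau:=-\log(-t)$ and $\zeta:=e^{\tau/2}x$. A graph $e^{\tau/2}|y|=\sqrt{2q}+v(\zeta,y/|y|,\tau)$ moves by mean curvature if and only if
\begin{equation}\label{eq:v}
\p_\tau v=\cL v+Q(v,\nabla v,\nabla^2v),\qquad\cL:=\Delta_\zeta-\tfrac12\zeta\cdot\nabla_\zeta+\tfrac1{2q}\Delta_{S^q}+1 .
\end{equation}
The function $Q$ is smooth, does not depend on $\zeta$ or $\tau$, and vanishes to second order at $0$.

Spherical harmonics $Y_l$ of degree $l$ satisfy $\Delta_{S^q}Y_l=-qa_lY_l$, where $a_l:=l(l+q-1)/q$. Thus $a_0=0$, $a_1=1$, and $a_l>2$ for $l\ge2$. The operator $-\cL$ is self-adjoint in $L^2(e^{-|\zeta|^2/4})$, whose norm we denote by $\|\cdot\|$. Its eigenfunctions are products of Hermite polynomials of multi-degree $\alpha$ with the $Y_l$. The eigenvalues are $\frac12(|\alpha|+a_l)-1\in\frac1{2q}\mathbb Z$.

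We write $f=\cO(\gamma)$ if there are $\kappa>0$ and $m$ such that, for every $j$,
\[
|\nabla^jf|\le C_je^{-\gamma\tau}\jz^m\quad\text{for }|\zeta|\le e^{\kappa\tau}\text{ and large }\tau .
\]
Here $\jz=(1+|\zeta|^2)^{1/2}$, and $\nabla$ acts on the space variables.

The almost solutions depend on \emph{data} $(W,c,f_2,f_3,\dots)$. Here $W$ and $c$ are as in the introduction, and $f_l$ is a power series in $x$ whose coefficients are spherical harmonics of degree $l$. We give a term $x^\alpha$ of $W$, $c$, $f_l$ the \emph{degree} $|\alpha|$, $|\alpha|+1$, $|\alpha|+a_l$ respectively. All degrees exceed $2$. In this section the data are \emph{polynomial}, that is, they have finitely many terms.

Put $z:=y-c(x)=r\omega$. Let $\cR$ be the ring of formal power series in $\xi\in\R^k$, $x\in\R^k$ and $\varrho$, whose coefficients are polynomials in $\omega\in S^q$ and $\log r$. We think of
\begin{equation}\label{eq:subs}
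\xi=\nabla W(x)/r,\qquad\varrho=r^{1/q},
\end{equation}
and differentiate accordingly. Give $\xi,x,\varrho$ the \emph{weights} $1,2,3$. Call a term $r^2\xi^\beta x^\alpha\varrho^mY_l(\omega)$, without logarithm, \emph{resonant} if its total power of $r$, namely $2+m/q-|\beta|$, equals $a_l$. Let $I\subset\cR$ be the ideal generated by $x$ and $\varrho$.

\begin{lemma}\label{lem:formal}
There is a unique $G\in\cR$ of positive weight such that
\begin{equation}\label{eq:ansatz}
\hat u:=W(x)-\frac{r^2}{2q}+r^2G
\end{equation}
solves \eqref{eq:F} formally, and the resonant terms of $r^2G$ add up to $\sum_{l\ge2}r^{a_l}f_l$. Moreover, with some constants $g_j$,
\begin{equation}\label{eq:G0}
G\equiv|\xi|^2\log r+\sum_{j\ge2}g_j|\xi|^{2j}\pmod I .
\end{equation}
\end{lemma}
\begin{proof}
In the coordinates $(x,z)$ the Euclidean derivatives are $\nabla_z$ and $\p_{x_i}-\p_ic\cdot\nabla_z$. The operators $r\nabla_z$ and $D:=r\p_r$ preserve weights and preserve $I$. The operator $r\p_{x_i}$ sends $x_j$ to $\delta_{ij}\varrho^q$, and $\xi_j$ to $\p_i\p_jW=O(|x|)$. So it raises weights and maps $\cR$ into $I$. Also $\p_ic\in I$.

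Hence the entries of $\nabla\hat u/r$ and $\nabla^2\hat u$ lie in $\cR$, and $|\nabla\hat u/r|^2$ is $q^{-2}$ plus terms of positive weight. Thus $F[\hat u]\in\cR$, and it has positive weight because $F[B_0]=0$.

The linearization of $F$ at the cylinder is
\begin{equation}\label{eq:L}
L=\Delta_x+\frac qr\p_r+\frac1{r^2}\Delta_{S^q}.
\end{equation}
So adding to $G$ a term $g$ of weight $j\ge1$ changes $F[\hat u]$ by $(q(D+2)+\Delta_{S^q})g$, up to terms of larger weight. On $\xi^\beta x^\alpha\varrho^mY_l$ times a polynomial in $\log r$, this operator acts as
\[
q\Big(2+\frac mq-|\beta|-a_l+\frac d{d\log r}\Big).
\]
It is onto, and its kernel consists of the resonant terms. This determines $G$ weight by weight.

Modulo $I$ the same recursion is the one for $W$ linear, $c=0$ and $f_l=0$. For $G$ independent of $\omega$, and $Z:=-1/q+(D+2)G$, the equation then reads
\[
1+qZ+\frac{|\xi|^2(D+1)Z}{|\xi|^2+Z^2}=0 .
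\]
It has a solution $Z=-1/q+|\xi|^2+\cdots$ in $\R[[|\xi|^2]]$. Solving for $G$ gives \eqref{eq:G0}, by uniqueness.
\end{proof}

The \emph{almost solution} $\bar u$ of weight $J$ is the function obtained from \eqref{eq:ansatz} by keeping the terms of $G$ of weight at most $J$ and substituting \eqref{eq:subs}. We estimate it first in the collapse variables. Fix $\gamma_0\in(0,\frac1{2q})$.

\begin{lemma}\label{lem:inner}
{\rm(a)} Near the cylinder, the level sets of $\bar u$ are graphs of a function $\bar v=\cO(\gamma_0)$. It solves \eqref{eq:v} up to an error $\cO(J/7q)$, and it changes by $\cO(J/7q)$ if $J$ is increased.

{\rm(b)} Let $a>2$, $\lambda:=\frac a2-1$, and let $J$ be large. Adding terms of degree $a$ to the data changes $\bar v$ by $e^{-\lambda\tau}\phi+\cO(\lambda+\gamma_0)$. The map from the added terms to $\phi$ is a linear isomorphism onto $\ker(\cL+\lambda)$.
\end{lemma}
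\begin{proof}
Substitute \eqref{eq:subs}, and grade the result by giving $x^\alpha r^s\log^jr$ the degree $|\alpha|+s$. A term of $G$ of weight $j$ has degree at least $j/3q$. Passing from $z$ to $y$ by Taylor expansion in $c(x)$ adds only terms of higher degree. On the sets where $e^{\tau/2}|y|\asymp1$, a term of degree $a$, multiplied by $e^\tau$, is $\cO(\gamma)$ for every $\gamma<\frac a2-1$. The Taylor remainders obey the same bounds. Now (a) follows from the implicit function theorem and Lemma \ref{lem:formal}.

For (b), consider finite sums $h$ of terms $x^\alpha r^sY_l\log^jr$ with $Lh=0$. By \eqref{eq:L}, the terms of $h$ with the least $s$ are resonant, that is, $s=a_l$ and $j=0$. So $h$ is determined by its resonant part. Each resonant term extends to such an $h$, namely to $r^{a_l}Y_l$ times a heat polynomial in $x$ and $-r^2/2q$. Evaluating $e^\tau h$ at $x=e^{-\tau/2}\zeta$, $r^2=2qe^{-\tau}$ identifies the $h$ of degree $a$ with $e^{-\lambda\tau}\ker(\cL+\lambda)$.

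Let $\hat u$, $\hat u'$ be the two formal solutions, and let $E$ be their difference as series in $(x,z)$. The resonant part of $E$ is $W'-W+\sum r^{a_l}(f_l'-f_l)$, which has degree $a$. Let $a'$ be the smaller of $a$ and the lowest degree in $E$. As a series in $(x,y)$, the difference $\hat u'-\hat u$ has no terms of degree below $a'$. Its part $h$ of degree $a'$ is that of $E+(c'-c)\cdot y/q$, and $Lh=0$ because both series solve \eqref{eq:F}.

If $a'<a$, then $h\ne0$ has no resonant part, which is impossible. So $a'=a$, and the resonant part of $h$ is
\[
W'-W+\tfrac1q(c'-c)\cdot y+\sum_{l\ge2}r^{a_l}(f_l'-f_l).
\]
This is an arbitrary resonant expression of degree $a$. Finally, the graph function changes by $\sqrt{q/2}\,e^\tau h+\cO(\lambda+\gamma_0)$.
\end{proof}

Next we estimate $\bar u$ in a much larger region. Let $p:=|\nabla W(x)|$ and $\rho:=(|x|^2+r^2)^{1/2}$. For small $\xi_0,\delta>0$ define
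\[
\cD_\delta:=\{r>0,\ p\le\xi_0r,\ \rho\le\delta\}.
\]

\begin{lemma}\label{lem:outer}
Assume \eqref{eq:type}, and let $J\ge(3q+1)M$ for an integer $M\ge1$. If $\xi_0$ and $\delta$ are small, then on $\cD_\delta$
\begin{gather}
\bar u=W-\frac{r^2}{2q}+p^2\log r+r^2\big(O(|\xi|^4)+o(1)\big),\label{eq:out1}\\
r^{-1}\big|\nabla\bar u+(0,z/q)\big|+\big|\nabla^2\bar u-\nabla^2(B_0(|y|))\big|=O(|\xi|)+o(1),\label{eq:out2}\\
|F[\bar u]|\lesssim|\xi|^M+\rho^M,\label{eq:out3}
\end{gather}
where $o(1)$ refers to $\rho\to0$.
\end{lemma}
\begin{proof}
By \eqref{eq:type} we have $r\gtrsim\rho^N$ on $\cD_\delta$, so $|\log r|\lesssim|\log\rho|$. Hence every monomial in $I$, with any power of $\log r$, is $o(1)$. Together with \eqref{eq:G0} this gives \eqref{eq:out1}. Modulo $I$, the entries of $\nabla\bar u/r$ and $\nabla^2\bar u$ involve $G$ only through $(D+2)G$, which contains no logarithm. This gives \eqref{eq:out2}.

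The function $|\nabla\bar u/r|^2F[\bar u]$ is a finite sum of terms $\xi^\beta x^\alpha\varrho^mY_l\log^jr$ of weight greater than $J$, and $j>0$ occurs only in $I$. If $|\alpha|+m>qM$, such a term is $O(\rho^M)$. Otherwise $|\beta|\ge M$, and it is $O(|\xi|^M)$.
\end{proof}

\section{Reparametrization of Solutions by Power Series}\label{sec:rep}
In this section we show that every degenerate singular point has data. Let $v$ solve \eqref{eq:v}, let $\bar v$ solve it up to an error, and suppose that both have $C^2$ norm at most $1$. Then $d:=v-\bar v$ satisfies
\begin{equation}\label{eq:d}
\p_\tau d+\tfrac12\zeta\cdot\nabla_\zeta d-\mathsf a\cdot\nabla^2d-\mathsf b\cdot\nabla d-\mathsf c\,d=f,
\end{equation}
where $-f$ is the error. The matrix $\mathsf a$ is uniformly positive, and $\mathsf a,\mathsf b,\mathsf c$ are bounded by a constant $C_0=C_0(n)$. By interior estimates for $v$, their space derivatives are bounded too. So the usual interior estimates hold for $d$, on parabolic cylinders of unit size which move with the drift $\frac12\zeta$.

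The drift also provides barriers. If $m\ge2\gamma+2C_0+4$ and $|\zeta|\ge R(m)$, then
\begin{equation}\label{eq:barrier}
\text{the left side of \eqref{eq:d}, applied to }e^{-\gamma\tau}|\zeta|^m,\text{ is at least }e^{-\gamma\tau}|\zeta|^m .
\end{equation}

\begin{lemma}\label{lem:growth}
Let \eqref{eq:d} hold for $|\zeta|\le e^{\kappa\tau}$, with $f=\cO(\gamma)$. If $d=O(e^{-\gamma\tau})$ in $L^2$ of every compact set, then $d=\cO(\gamma)$.
\end{lemma}
\begin{proof}
Choose $m\ge\gamma/\kappa$ so large that \eqref{eq:barrier} holds and $|f|\lesssim e^{-\gamma\tau}\jz^m$. A large multiple of $e^{-\gamma\tau}|\zeta|^m$ dominates $|d|$ at an initial time, at $|\zeta|=R(m)$ by interior estimates, and at $|\zeta|=e^{\kappa\tau}$ since $|d|\le2$. Apply the maximum principle and then the interior estimates.
\end{proof}

\begin{proposition}\label{prop:exp}
At a degenerate singular point there are unique data with the following property. For every $\gamma$, if the data are truncated at a sufficiently large degree and $J$ is sufficiently large, then $v-\bar v=\cO(\gamma)$.
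\end{proposition}

These data define the profile $W$ and the axis $c$, relative to the chosen coordinates.

\begin{proof}
By (R2) and Lemma \ref{lem:growth} with $\bar v=0$, we have $v=\cO(\gamma_0)$ after decreasing $\gamma_0$. Suppose that $d=v-\bar v=\cO(\gamma)$ for some polynomial data and large $J$, where $\gamma\ge\gamma_0$. Let $\chi$ be a cutoff at $|\zeta|\sim e^{\kappa\tau}$ with $\kappa$ small. Since $Q$ is quadratic,
\[
\|(\p_\tau-\cL)(\chi d)\|\lesssim e^{-(\gamma+\gamma_0)\tau}.
\]
The interval $[\gamma,\gamma+\gamma_0)$ contains at most one eigenvalue $\lambda$ of $-\cL$. Integrating the equations for the spectral components, and using $\|\chi d\|\lesssim e^{-\gamma\tau}$, we find
\[
\|\chi d-e^{-\lambda\tau}\phi\|\lesssim e^{-(\gamma+\gamma_0/2)\tau}
\]
with $\phi\in\ker(\cL+\lambda)$, or with $\phi=0$ if there is no such eigenvalue.

By Lemma \ref{lem:inner}(b) we can remove $\phi$ by adding terms of degree $2\lambda+2$ to the data. Lemma \ref{lem:growth} then gives $v-\bar v=\cO(\gamma+\gamma_0/2)$. Iteration proves existence. Uniqueness follows by applying Lemma \ref{lem:inner}(b) to the lowest degree in which two data differ.
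\end{proof}

The graphs of $v$ sweep out each cone $\{|x|\le Rr\}$ near $0$. So the estimate $v-\bar v=\cO(\gamma)$ implies
\begin{equation}\label{eq:cone}
|u-\bar u|\le C_Rr^{2\gamma+2}\quad\text{for }|x|\le Rr\text{ and small }r .
\end{equation}

\section{A priori Estimates}\label{sec:apriori}
The two propositions of this section are proved in Sections \ref{sec:prop} and \ref{sec:shoot}.

Fix polynomial data satisfying \eqref{eq:type}, an even integer $M>3N$, and an almost solution $\bar u$ as in Lemma \ref{lem:outer}. Define the majorant
\begin{equation}\label{eq:psi}
\psi:=\frac{\rho^M}r+\frac{p^M}{r^{M-2}} .
\end{equation}
Consider pairs $(u,\delta)$, where $\delta$ is small and $u$ is a solution on $\{|X|<4\delta\}$ with $u(0)=0$ and $\nabla u(0)=0$. A family of such pairs is \emph{admissible} if the following hold, with constants independent of the pair:
\begin{itemize}
\item[(A1)] $|\nabla^2u|\le C$;
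\item[(A2)] for every $R$, $|u-\bar u|\le C_R\psi$ on $\cD_\delta\cap\{|x|\le Rr\}$;
\item[(A3)] $|u-\bar u|\le C\psi$ on $\cD_\delta\setminus\cD_{\delta/2}$.
\end{itemize}
For a single pair, (A3) is automatic. Note that nothing is assumed along the side $p=\xi_0r$ of $\cD_{\delta/2}$.

\begin{proposition}\label{prop:prop}
For an admissible family there is $C'$ such that $|u-\bar u|\le C'\psi$ on $\cD_\delta$, for every pair.
\end{proposition}

\begin{corollary}\label{cor:asym}
Let $(u_j,\delta_j)$ belong to an admissible family, and let $X_j\ne0$ with $|X_j|/\delta_j\to0$. Then \eqref{eq:asym} holds for $u_j$ at $X_j$ as $j\to\infty$. Along a subsequence, the parabolic rescalings of $u_j$ about $X_j$ at the scale $\sigma(X_j)$ converge in $C^1_{\rm loc}(\R^{n+1})$ to a space-time translate of the cylinder or of \eqref{eq:bowl}.
\end{corollary}
\begin{proof}
Let $x_j,r_j,p_j$ be the values at $X_j$. It suffices to argue along subsequences. Since $r\gtrsim\rho^N$ on $\cD_\delta$ and $M>3N$, we have
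\begin{equation}\label{eq:psi2}
\psi=r^2(|\xi|^M+o(1))\quad\text{as }\rho\to0 .
\end{equation}

Suppose first that $r_j/p_j$ is bounded. Put
\[
\tilde u_j(x,y):=p_j^{-2}\big[u_j(x_j+p_jx,\,c(x_j)+p_jy)-W(x_j)-p_j^2\log p_j\big].
\]
On bounded sets $\nabla W(x_j+p_jx)=\nabla W(x_j)+O(|x_j|p_j)$, and $|x_j|\log p_j\to0$ by \eqref{eq:type}. We may assume that $\nabla W(x_j)/p_j\to e$. By (A1), Proposition \ref{prop:prop}, \eqref{eq:psi2} and \eqref{eq:out1}, a subsequence converges in $C^1_{\rm loc}$ to a solution $\tilde u$ with bounded Hessian and
\[
\tilde u=e\cdot x-\frac{|y|^2}{2q}+\log|y|+O(|y|^{-2})\quad\text{for }|y|>1/\xi_0,
\]
uniformly in $x$. Lemma \ref{lem:liou} with $R\to\infty$ gives $\tilde u=e\cdot x+U(|y|)$.

If $p_j/r_j\to0$, rescale by $r_j$ and subtract $W(x_j)+p_j^2\log r_j$. In the same way the limit equals $B_0(|y|)$ for $y\ne0$, and so everywhere. In both cases \eqref{eq:asym} is the $C^1$ convergence, read at the image of $X_j$.
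\end{proof}

The second estimate produces flows with prescribed data.

\begin{proposition}\label{prop:shoot}
Fix any polynomial data, $\gamma>1$ with $2q\gamma\notin\mathbb Z$, a weight $J\ge7q(\gamma+1)$, and $\kappa_0>0$. Suppose that for each large $\tau_0$ we are given, at the time $-e^{-\tau_0}$, a smooth compact domain with $H>0$. Suppose that the part of its boundary in the slab $|\zeta|\le e^{\kappa_0\tau_0}$ is the graph of $\bar v+\cO(\gamma+1)$.

Then for large $\tau_0$ this graph function can be changed inside the slab, by $O(e^{-\gamma\tau_0/2})$ in each $C^j$ norm, so that the resulting level set flow is the graph of a function $v$ for $|\zeta|\le e^{\kappa\tau}$, $\tau\ge\tau_0$, and there
\begin{equation}\label{eq:shoot}
|v-\bar v|\le Ce^{-\gamma\tau}\jz^m .
\end{equation}
The constants $\kappa>0$, $C$ and $m$ do not depend on $\tau_0$.
\end{proposition}

\section{Proof of Main Theorem \ref{thm:main}}\label{sec:main}
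Truncate the data of Proposition \ref{prop:exp} at a large degree. By Lemma \ref{lem:C11} and \eqref{eq:cone}, the single pair $(u,\delta)$ is admissible. Corollary \ref{cor:asym} gives Statement (i). Since $-B_p'(r)\asymp r$ and $B_p(r)=p^2\log\sigma+O(\sigma^2)$, it follows that
\begin{equation}\label{eq:rough}
|\nabla u|\asymp\sigma,\qquad|\nabla u|\ge(1-o(1))p,\qquad u-W=p^2\log\sigma+O(\sigma^2).
\end{equation}
In particular $H\asymp1/\sigma$, so Corollary \ref{cor:asym} also gives Statement (iii).

Since $\sigma\gtrsim|X|^N$, the origin is the only critical point nearby. To construct $\Phi$, put $f:=W(x)-r^2/2q$ and $u_s:=(1-s)f+su$ for $0\le s\le1$. By \eqref{eq:asym}, up to $o(\sigma)$, the $x$-components of $\nabla u$ and $\nabla f$ are both $\nabla W$. Their $y$-components are, up to $o(\sigma)$, negative multiples of $\omega$ of size $\asymp r$. Hence $|\nabla u_s|\gtrsim\sigma$. The vector field
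\[
V_s:=-(u-f)\frac{\nabla u_s}{|\nabla u_s|^2}
\]
is smooth away from $0$, and $|V_s|\lesssim\sigma+p|\log\sigma|\lesssim|X|$. Its flow $\Phi_s$ therefore consists of germs of homeomorphisms fixing $0$, and $u_s\circ\Phi_s=f$. A smooth change of the variable $y$ turns $f$ into $W(x)-|y|^2$. This proves Statement (ii).

We turn to Statement (iv). If $W\ge0$, then $|\nabla^2W|\lesssim|x|$ implies $p^2\lesssim|x|W$. So $p^2|\log\sigma|\le W$ near $0$, and \eqref{eq:rough} gives $-u\lesssim\sigma^2$. Thus $H\lesssim|t|^{-1/2}$ for $t<0$.

Otherwise let $\mu(t)$ be the minimum in Statement (iv). It is a positive semialgebraic function of small $t<0$, so $\mu(t)=(C_1+o(1))|t|^\vartheta$ with $C_1>0$ and $\vartheta$ rational. The \L ojasiewicz inequality gives $\vartheta<1$. Let $d(t)$ be the distance from $0$ to $\{W=t\}$. It is semialgebraic, and $d(t)\gtrsim|t|^{1/3}$. At a nearest point $\nabla W$ is radial, so there $|\nabla W|=1/|d'(t)|\asymp|t|/d(t)$. Hence $\vartheta\ge\frac23$.

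Choose a semialgebraic curve $x(t)$ of minimizers. At $(x(t),c(x(t)))$ we have $|\nabla u|=(1+o(1))\mu(t)$ by \eqref{eq:asym}. There also $u=t+O(|t|^{2\vartheta}|\log|t||)=(1+o(1))t$. By the intermediate value theorem, $\min_{u=t}|\nabla u|\le(1+o(1))\mu(t)$.

Conversely, at a point where this minimum is attained we have $\sigma\lesssim|t|^\vartheta$. So $W(x)=(1+o(1))t$ by \eqref{eq:rough}, and $|\nabla u|\ge(1-o(1))\mu(W(x))=(1-o(1))\mu(t)$. This proves Statement (iv). \hfill$\square$

\section{Proofs of Theorem \ref{thm:exist} and of the Corollaries}\label{sec:exist}
\begin{proof}[Proof of Theorem \ref{thm:exist}]
We apply Proposition \ref{prop:shoot} twice. The first application creates the singularity, and the second removes all others. We may assume that $\ell$ is so large that every series $P+O(|x|^\ell)$ is of finite type.

\emph{Step 1.} Take the data $(P,0,0,\dots)$ and $\gamma>\ell$. At a large time $\tau_0$, cut $\bar v$ off in $e^{\kappa_0\tau_0}\le|\zeta|\le2e^{\kappa_0\tau_0}$, with $\kappa_0$ small. Farther out, close the cylinder by a convex rim with $H>0$. Proposition \ref{prop:shoot} gives a level set flow with a degenerate singular point at the origin. By Lemmas \ref{lem:growth} and \ref{lem:inner}(b), its data agree with $(P,0,0,\dots)$ in all degrees below $2\gamma+2$. Let $u$ be its arrival time. Theorem \ref{thm:main} applies to $u$.

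\emph{Step 2.} Let $N$ be as in \eqref{eq:type}, fix an even $M>3N$, and take a new $\gamma>16M+\ell$ with $2q\gamma\notin\mathbb Z$. From now on $\bar u$ and $\bar v$ belong to a truncation of the data of $u$, so high that the graph function of $u$ is $\bar v+\cO(\gamma+1)$.

By Sard's theorem choose a small $\delta_0$ such that the sphere $|X|=\delta_0$ is transverse to $\{u=0\}$. For small $s=e^{-\tau_0}$ consider the domain $\{u\ge-s,\ |X|\le\delta_0\}$. Its corners are convex. Round them, keeping $H>0$, with bounds on all derivatives near the corners that are independent of $s$. By \eqref{eq:asym}, if $\kappa_0$ is small then the boundary in the slab consists only of the graph.

Proposition \ref{prop:shoot} gives closed mean convex flows starting at time $-s$, with arrival times $u_s$. Each has a degenerate singular point at $0$ with profile $P+O(|x|^\ell)$. We claim that
\begin{equation}\label{eq:close}
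|u_s-u|\le s^{\gamma/2}\quad\text{on }\{|X|\le\delta_0/2,\ -s\le u_s\le\sqrt s\}.
\end{equation}
Indeed, the initial hypersurface lies between the levels $u=-s\pm\frac12s^{\gamma/2}$. Near $|X|=\delta_0/2$ the two flows have the same initial data. By (R3) they are smooth there for a fixed time, with uniform bounds. Their Taylor series in time at $t=-s$ coincide, so for $t\le\sqrt s$ they differ there by less than any power of $s$. The comparison principle in the ball gives \eqref{eq:close}.

\emph{Step 3.} It remains to show that, for small $s$, the origin is the only critical point of $u_s$ with $u_s\le0$. Suppose that $X_s\ne0$ is another one, along a sequence $s\to0$. Outside any fixed ball about $0$ the initial hypersurfaces are uniformly smooth. So (R3) gives $X_s\to0$. Put $\sigma_s:=\sigma(X_s)$ and pass to subsequences as needed.

Suppose that $\sigma_s\ge s^{\gamma/8}$, and rescale both flows about $(X_s,u_s(X_s))$ at the scale $\sigma_s$. The error in \eqref{eq:close} is $o(\sigma_s^2)$. By Corollary \ref{cor:asym}, the rescalings of the flow of $u$ converge smoothly near the base point.
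\begin{itemize}
\item If $u_s(X_s)+s=o(\sigma_s^2)$, the rescaled initial hypersurfaces converge smoothly near the base point too. Here we use that the initial perturbation is small at the scale $\sqrt s$ and is supported where $\sigma\asymp\sqrt s$. So $X_s$ is regular by (R3).
\item Otherwise $\sigma_s^2\lesssim s$, and the rescaled flows exist in a fixed space-time neighbourhood of the base point. So $X_s$ is regular by \eqref{eq:close} and (R4).
\end{itemize}
Both conclusions contradict the choice of $X_s$.

Hence $\sigma_s<s^{\gamma/8}$, and $|X_s|\lesssim\sigma_s^{1/N}\le s^2$. The pairs $(u_s,s)$ form an admissible family. Condition (A1) follows from the last part of (R1), at the scale $\sqrt s$, and Lemma \ref{lem:C11}. Condition (A2) follows from \eqref{eq:shoot}, as \eqref{eq:cone} did. Condition (A3) follows from \eqref{eq:close} and Proposition \ref{prop:prop} for $u$, because $\psi\gtrsim s^{M-1}$ on $\cD_s\setminus\cD_{s/2}$. By Corollary \ref{cor:asym}, $|\nabla u_s(X_s)|\asymp\sigma_s>0$. This contradiction completes the proof.
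\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:top}]
By the splitting lemma, $f=g(x'')+|x'|^2-|y|^2$ in analytic coordinates. Here $y\in\R^{q+1}$ with $q\ge1$, and $g$ vanishes to order at least three and has an isolated critical point. If there are no variables $x=(x',x'')$, take a round sphere. Otherwise a radial homeomorphism replaces $|x'|^2$ by $|x'|^4$. The function $g(x'')+|x'|^4$ satisfies \eqref{eq:type}, so it is topologically equivalent to every polynomial that agrees with it to a high order \cite{Kuo}. Apply Theorem \ref{thm:exist} to a high Taylor polynomial, and then Theorem \ref{thm:main}(ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rate}]
Give the variables $x_i$ positive integer weights $w_i$, the least being $b$. Let $g_1,\dots,g_m$ be weighted homogeneous polynomials of order at least two, with no common real zero except $0$. Suppose that $g_m$ is a monomial, that its weight $a$ is the largest, and that the other $g_j$ vanish on the curve $x_i=s^{w_i}$. Put $P:=-\sum g_j^2$.

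Differentiating along $\sum w_ix_i\p_i$ gives $|x||\nabla P|\gtrsim|P|$. Weighted homogeneity gives $|P|\gtrsim|x|^{2a/b}$. So $0$ is an isolated critical point, and $|\nabla P|\gtrsim|P|^{1-b/2a}$. No smaller exponent $\vartheta$ is possible. Indeed, integrating $|\nabla P|\gtrsim|P|^\vartheta$ along gradient lines gives $|x|\lesssim|P|^{1-\vartheta}$, whereas $|P|\asymp|x|^{2a/b}$ on the curve. These facts persist if $P$ is changed by $O(|x|^\ell)$ with $\ell$ large. By Theorems \ref{thm:exist} and \ref{thm:main}(iv), the exponent $1-\frac b{2a}$ occurs.

In $\R^4$ take $k=2$, $q=1$, the weights $b,b+1$, the polynomial $g_1=x_2^b-x_1^{b+1}$, and any monomial $g_2$ of weight $a$.

For rational $\vartheta\in[\frac78,1)$ write $1-\vartheta=\frac b{2a}$ with $b\ge2$ and $a\ge4b$. Take variables $x_0,\dots,x_{b-1}$ with $w_i=b+i$, and abbreviate $x_b:=x_0^2$. As the $g_j$ take the binomials $x_ix_j-x_{i'}x_{j'}$ with indices in $[0,b]$ and $i+j=i'+j'$, followed by a monomial of weight $a$. The relations $x_i^2=x_{i-1}x_{i+1}$ and $x_0^3=x_1x_{b-1}$ show that, on the zero set of the binomials, all variables vanish as soon as one does.
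\end{proof}

\section{Proof of Proposition \ref{prop:prop}}\label{sec:prop}
Suppose that there is no such $C'$. Then there are pairs $(u_j,\delta_j)$ and numbers $\epsilon_j>0$ with
\begin{equation}\label{eq:A}
A_j:=\sup_{\cD_{\delta_j}}\frac{|u_j-\bar u|-\epsilon_j}\psi\to\infty .
\end{equation}
The set $\cD_{\delta_j}\cup\{0\}$ is compact, and $u_j-\bar u\to0$ at the origin. So the supremum is attained at a point $X_j$. We may assume that $u_j-\bar u$ has a fixed sign $\pm$ there. Let $x_j,r_j,p_j,\rho_j$ be the values at $X_j$.

By (A1) the quotient is bounded where $\rho$ is bounded below. Together with (A2) and (A3) this gives
\begin{equation}\label{eq:pos}
\rho_j\to0,\qquad\rho_j\le\delta_j/2,\qquad|x_j|/r_j\to\infty .
\end{equation}
The size of the majorant at its own scale is
\[
g_j:=A_j\psi(X_j)/r_j^2 .
\]
We show that $g_j$ is bounded, that it cannot tend to $0$, and that it cannot have a positive limit.

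\emph{Step 1: $g_j$ is bounded.} The sphere $S_j:=\{x=x_j,\ r=2r_j\}$ lies in $\cD_{\delta_j}$. On it $\psi\le\frac23\psi(X_j)$, by \eqref{eq:psi} and \eqref{eq:pos}. By (A1), $\pm u_j+C|z|^2$ is convex in $z$. By \eqref{eq:out2}, $\bar u$ varies by $O(r_j^2)$ on $\{x=x_j,\ r_j\le r\le2r_j\}$. Therefore
\[
\epsilon_j+g_jr_j^2=\pm(u_j-\bar u)(X_j)\le\max_{S_j}\pm(u_j-\bar u)+Cr_j^2\le\epsilon_j+\tfrac23g_jr_j^2+Cr_j^2 .
\]
So $g_j\le3C$. It follows that
\begin{equation}\label{eq:small}
A_j(p_j/r_j)^M\lesssim1,\qquad A_j\rho_j^M\lesssim r_j^3 .
\end{equation}
In particular $p_j/r_j\to0$, and $X_j$ is an interior point of $\cD_{\delta_j}$. With $\varphi_j:=\bar u\pm A_j\psi$, the function $\pm(u_j-\varphi_j)$ has a local maximum at $X_j$.

\emph{Step 2: derivatives of $\psi$.} We claim that at $X_j$ only the explicit powers of $r$ in \eqref{eq:psi} need to be differentiated. More precisely, all other contributions to $r|\nabla\psi|+r^2|\nabla^2\psi|$ are $o(\psi)$.

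This is clear for the factor $\rho^M$, by \eqref{eq:pos}, and for the terms coming from $c(x)$, as $\nabla c(x_j)\to0$. The contribution of the polynomial $p^M$, divided by $r^2$, is at most a constant times
\[
|x||\xi|^{M-1}+|x|^2|\xi|^{M-2}.
\]
If $|\xi|\ge|x|^{1-1/M}$, this is $O(|x|^{1/M}|\xi|^M)$. Otherwise it is $O(|x|^{M-1})=o(\rho^M/r^3)$. This proves the claim. Hence, at $X_j$,
\begin{equation}\label{eq:Lpsi}
\frac{A_j|\nabla\psi|}r+A_j|\nabla^2\psi|\lesssim g_j,\qquad A_jL\psi\le-(q-o(1))g_j .
\end{equation}
Here $L$ is the linearization \eqref{eq:L} at the cylinder with axis $\{y=c(x_j)\}$.

\emph{Step 3: no subsequence of $g_j$ tends to $0$.} The operator $F$ is a smooth function of $(\nabla u/r,\nabla^2u)$ near the values for this cylinder. By \eqref{eq:out2}, the values for $\bar u$ at $X_j$ are within $o(1)$ of them. By \eqref{eq:out3}, $|F[\bar u]|\lesssim\psi/r^2=g_j/A_j$ at $X_j$. So if $g_j\to0$, then $\nabla\varphi_j(X_j)\ne0$, and \eqref{eq:Lpsi} gives
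\[
\pm F[\varphi_j](X_j)=A_jL\psi+o(g_j)<0 .
\]
This contradicts \eqref{eq:visc}.

\emph{Step 4: no subsequence of $g_j$ tends to $g>0$.} Suppose that one does, and put
\[
\tilde u_j(x,y):=r_j^{-2}\big[u_j(x_j+r_jx,\,c(x_j)+r_jy)-u_j(X_j)\big]+B_0(1).
\]
The point $X_j$ corresponds to a point $(0,\omega_j)$ with $|\omega_j|=1$. There $\nabla\tilde u_j$ is bounded, since $\nabla u_j=\nabla\varphi_j$ at $X_j$. By (A1) and \eqref{eq:pos}, a subsequence converges to a solution $\tilde u$ on $\R^{n+1}$ with bounded Hessian. It equals $B_0(|y|)$ at a point with $|y|=1$. By \eqref{eq:out2}, the same rescaling applied to $\bar u$ converges to $B_0(|y|)$, locally uniformly on $\{y\ne0\}$.

For bounded $x$ we have $p(x_j+r_jx)=p_j+O(\rho_jr_j)$. By \eqref{eq:small}, $A_j^{1/M}\rho_j\to0$, and so
\[
A_j^{1/M}p(x_j+r_jx)/r_j=A_j^{1/M}p_j/r_j+o(1).
\]
Hence $\limsup A_j\psi/r_j^2\le g/2$ on the rescaled set $\{|y|=2\}$, locally uniformly in $x$. Now use $\pm(u_j-\bar u)\le\epsilon_j+A_j\psi$ on this set, and subtract the equality at $X_j$. In the limit,
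\[
\pm\big(\tilde u-B_0(|y|)\big)\le-g/2\quad\text{on }\{|y|=2\}.
\]
The left side vanishes at a point with $|y|=1$. This contradicts Lemma \ref{lem:liou}. \hfill$\square$

\section{Lyapunov-Schmidt Splitting and Proof of Proposition \ref{prop:shoot}}\label{sec:shoot}
We use the following stability property of the cylinder. It follows from (R3) by compactness, since the cylinder is the only flow of bounded curvature with its initial data.
\begin{itemize}
\item[(S)] There is $\epsilon>0$ such that, if at time $\tau$ the rescaled flow in the slab $|\zeta-\zeta_0|\le1/\epsilon$ is a graph of $C^4$ norm at most $\epsilon$, then at time $\tau+h$, $0\le h\le2$, it is a graph of $C^2$ norm at most $\frac12$ in the slab $|\zeta-e^{h/2}\zeta_0|\le1$.
\end{itemize}
No further sheet can enter the slab, because the domains of a mean convex flow decrease.

Let $\Pi$ be the spectral projection of $-\cL$ onto the eigenvalues below $\gamma$. Its range is finite-dimensional and consists of polynomials. Choose $m_1\ge2\gamma+2C_0+4$ larger than their degrees, and larger than the exponents of $\jz$ in the bounds for $\bar v$, for its error, and for the initial data. Choose $\kappa<\min(\kappa_0,\frac18)$ so small that these bounds hold for $|\zeta|\le e^{2\kappa\tau}$ and $2\kappa m_1\le\gamma_0$. Let $\chi$ be a cutoff equal to $1$ for $|\zeta|\le\frac14e^{\kappa\tau}$ and to $0$ for $|\zeta|\ge\frac12e^{\kappa\tau}$.

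Add $e^{-\gamma\tau_0}\chi\phi$ to the initial graph function, where $\phi\in\operatorname{Ran}\Pi$ and $\|\phi\|\le2$. This change is $O(e^{-\gamma\tau_0/2})$, so it keeps $H>0$. For the resulting flow put
\[
d:=v-\bar v,\qquad\eta:=e^{\gamma\tau}\chi d .
\]
Below, $o(1)$ refers to $\tau_0\to\infty$ and is uniform in $\tau$ and $\phi$. At time $\tau_0$ we have $\|\eta-\phi\|=o(1)$.

Assume that on an interval $[\tau_0,\tau_1]$
\begin{equation}\label{eq:boot}
\text{the flow in }|\zeta|\le e^{\kappa\tau}\text{ is a graph of }C^2\text{ norm at most }1,\qquad\|\eta\|\le3 .
\end{equation}

\emph{The graph persists.} Let $m\ge m_1$ satisfy $\kappa m\ge\gamma$ and $m\ge2\kappa m+2C_0+4$. We apply \eqref{eq:barrier} with the pairs of exponents $(\gamma,m_1)$ and $(\kappa m,m)$. On compact sets $|d|\lesssim e^{-\gamma\tau}$, by \eqref{eq:boot}, the initial bounds and interior estimates. The maximum principle gives
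\begin{equation}\label{eq:two}
|d|\le C_me^{-\gamma\tau}\jz^{m_1}+2\big(e^{-\kappa\tau}|\zeta|\big)^m\lesssim e^{-\gamma\tau}\jz^m .
\end{equation}
By interior estimates, the $C^4$ norm of $v$ on $|\zeta|\le e^{\kappa\tau-1/4}$ is at most $Ce^{-m/4}+o(1)$, where $C$ does not depend on $m$. Fix $m$ so that this is less than $\epsilon$.

For $1\le h\le2$ we have $\frac h2-\frac14>\kappa h$. So (S) gives the first condition in \eqref{eq:boot}, with norm at most $\frac12$, on $[\tau_0+1,\tau_1+2]$. On $[\tau_0,\tau_0+2]$ it follows from (S) applied to the initial data, which are small on a larger slab. Thus the first condition in \eqref{eq:boot} holds for as long as the second does, and for some time beyond.

\emph{The effective equation.} By \eqref{eq:two} and interior estimates, on the support of $\chi$
\[
|Q(v,\nabla v,\nabla^2v)-Q(\bar v,\nabla\bar v,\nabla^2\bar v)|\lesssim e^{-(\gamma+\gamma_0)\tau}\jz^{2m}.
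\]
The error of $\bar v$ is $\cO(\gamma+1)$. The terms with derivatives of $\chi$ have norm smaller than any power of $e^{-\tau}$. Hence
\[
\|\p_\tau\eta-(\cL+\gamma)\eta\|=o(1).
\]
Let $\theta>0$ be the distance from $\gamma$ to the spectrum of $-\cL$. It follows that
\begin{equation}\label{eq:split}
\|(1-\Pi)\eta\|=o(1),\qquad\frac d{d\tau}\|\Pi\eta\|\ge\theta\|\Pi\eta\|-o(1).
\end{equation}

\emph{Choice of $\phi$.} The map $\phi\mapsto\Pi\eta(\tau_0)$ is affine and within $o(1)$ of the identity. So we may use $\Pi\eta(\tau_0)$, ranging over the closed unit ball of $\operatorname{Ran}\Pi$, as the parameter.

Suppose that for every value of the parameter $\|\Pi\eta\|$ reaches $1$, at a first time $\tau_*$. By \eqref{eq:split}, the conditions \eqref{eq:boot} hold until slightly after $\tau_*$, and $\|\Pi\eta\|$ crosses $1$ with positive speed. Mean convex level set flows depend continuously on their initial data, by comparison with time translates. Hence $\tau_*$ and $\Pi\eta(\tau_*)$ are continuous in the parameter. On the unit sphere $\tau_*=\tau_0$. So $\Pi\eta(\tau_*)$ defines a retraction of the ball onto its boundary, which is impossible.

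Therefore $\|\Pi\eta\|<1$ for all $\tau\ge\tau_0$, for some $\phi$. For this $\phi$ the conditions \eqref{eq:boot} hold for all time, and \eqref{eq:two} gives \eqref{eq:shoot}. \hfill$\square$

\end{document}
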